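\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate{label=(\arabic*),itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\mal}{\mathsf{m}}
\newcommand{\CSP}{\mathrm{CSP}}

\title{A Dichotomy for Affine Integer Relaxations\\ of Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Lichter and Pago found a Maltsev template with seven elements whose constraint satisfaction problem is solved neither by a sublinear level of $\Z$-affine $k$-consistency or BA$^k$, nor by BLP+AIP or CLAP. We determine all finite templates with this behavior. For every finite template, either level $O(\sqrt n)$ of both hierarchies is exact on instances with $n$ variables, or both need level $\Omega(n)$. Explicit polymorphism identities decide which case holds. For Maltsev templates, the first alternative holds with a constant level. The smallest tractable template that needs a linear level has four elements and can be chosen Maltsev. The smallest one that defeats every constant level has three elements. Our three-element example needs level $\Theta(\sqrt n)$, so the bound in the dichotomy is optimal.
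\end{abstract}

\section{Introduction}

A finite relational structure $\A$, the \emph{template}, defines the problem $\CSP(\A)$ of deciding whether a given structure maps homomorphically to $\A$. Bulatov~\cite{Bul} and Zhuk~\cite{Z20} proved that this problem is in P if $\A$ has a weak near-unanimity (WNU) polymorphism; otherwise it is NP-complete. We call templates of the first kind \emph{tractable}. They include the templates with a Maltsev polymorphism.

Several much simpler algorithms are built on the \emph{width-$k$ affine relaxation}. It asks for integer weights on the partial homomorphisms with at most $k$ variables that sum to one and agree on overlaps. The \textbf{$\Z$-affine $k$-consistency algorithm}~\cite{DO} allows non-zero weights only on partial homomorphisms that survive $k$-consistency. The \textbf{BA$^k$ algorithm}~\cite{CZb} allows them only on the support of a non-negative rational solution. Its first level is \textbf{BLP+AIP}~\cite{BGWZ}, and \textbf{CLAP}~\cite{CZa} precedes BLP+AIP by repeated pruning with linear programs.

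The main theorem of Lichter and Pago~\cite{LP} gives a Maltsev template with seven elements on which all four algorithms fail, the first two for every $k\in o(n)$. The template expresses the disjunction of a linear system modulo $2$ and a linear system modulo $3$. We show that such disjunctions are the only reason for this kind of failure. The following identities say that a template cannot express them.

\begin{definition}\label{def:sep}
A template \emph{separates} the primes $p$ and $q$ if it has polymorphisms $f(x_1,\dots,x_{p^2};y)$ and $g(x;y_1,\dots,y_{q^2})$ such that $f$ satisfies the WNU identities for every fixed $y$, $g$ satisfies them for every fixed $x$, and
\[f(x,\dots,x;y)=g(x;y,\dots,y).\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $\A$ be a finite template.
\begin{enumerate}
\item If $\A$ separates every two distinct primes, then there is a constant $C$ such that $\Z$-affine $k$-consistency and BA$^k$ are correct on all instances with $n$ variables whenever $k\ge C\sqrt n$. If $\A$ is also Maltsev, then a constant $k$ suffices, even for the plain width-$k$ affine relaxation.
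\item Otherwise, there are $\varepsilon>0$ and unsatisfiable instances of arbitrarily large size $n$ that both algorithms accept for every $k\le\varepsilon n$. Moreover, neither BLP+AIP nor CLAP solves $\CSP(\A)$.
\end{enumerate}
\end{theorem}

\noindent The size of an instance counts elements and tuples. The criterion is decidable, because it suffices to check tractability and the primes up to $|A|$ (Corollary~\ref{cor:small}). In particular, constant levels of the two hierarchies solve the same Maltsev templates. We also replace the number seven by the optimal values.

\begin{theorem}\label{thm:small}
\leavevmode
\begin{enumerate}
\item There is a Maltsev template with four elements to which Theorem~\ref{thm:main}(2) applies. Theorem~\ref{thm:main}(1) applies to every tractable template with at most three elements.
\item There is a tractable template with three elements for which $\Z$-affine $k$-consistency and BA$^k$ need level $\Theta(\sqrt n)$, and which is solved neither by BLP+AIP nor by CLAP.
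\end{enumerate}
\end{theorem}

\noindent Two elements are not enough in~(2): a tractable Boolean template has bounded width or is affine, and it is solved by BLP+AIP~\cite{BGWZ}.

Much of the work after~\cite{LP} concerns \emph{singleton} algorithms, which repeatedly fix a value and solve the relaxation again. Zhuk~\cite{Z25} gave further small templates on which BLP+AIP fails. He showed that singleton BLP+AIP solves all tractable templates with at most seven elements but fails on the dihedral group of order eight. Barto, Hadek, and Zhuk~\cite{BHZ} solved that example on the second affine level, and proved that the power of each level depends only on the polymorphism minion. Very recently, Zhuk~\cite{Z26} proved that the singleton version of a constant level, and hence cohomological $k$-consistency~\cite{OC}, solves every tractable template. He names the description of the power of levels by identities as an open problem. Theorem~\ref{thm:main} gives such a description for solvability at some sublinear level and, for Maltsev templates, at some constant level. It does not settle the following.

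\begin{description}
\item[Open question:] Which templates without a Maltsev polymorphism are solved by a constant level?
\end{description}

\paragraph*{Our Techniques.}
The linear lower bound encodes the instances of~\cite{LP}, which build on Berkholz and Grohe~\cite{BG}, into the given template by the standard reduction from minor identities~\cite{BBKO}. The three-element example uses a single prime. It places Tseitin systems at the leaves of a pyramid of Horn clauses and uses the connection between Nullstellensatz proofs and reversible pebbling~\cite{RMNR}.

Most of the work is in the upper bound. Applying an endomorphism of an instance to a relaxed solution costs no levels, so we may assume that the instance is a core. Endomorphisms are themselves the solutions of an auxiliary instance, an idea of Mar\'oti~\cite{Mar} that is also used in~\cite{Bul}. We arrange that this instance involves fewer primes or has smaller domains, and solve it by induction. With several separated primes, this forces the relaxed solution to be an actual one. With a single prime, it reduces the problem to algebras that behave like $p$-groups. The same base case appears in~\cite{Z26}. The term $\sqrt n$ is the number of variables we fix in order to apply the structure theory of~\cite{Z20}. For Maltsev templates, an interpolation argument replaces this step at constant cost.

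\section{Preliminaries}

\paragraph{Instances and Polymorphisms.}
An \emph{instance} $I$ has finitely many variables $x$ with finite domains $D_x$, and constraints $(X,R)$, where the \emph{scope} $X$ is a set of variables and $R\subseteq\prod_{x\in X}D_x$. It is a \emph{$(d,r)$-instance} if $|D_x|\le d$ and $|X|\le r$ throughout. We always take $r\ge2$. A \emph{polymorphism} of $I$ is a family $f=(f_x)$ of operations on the domains that preserves every $R$. Unary ones are \emph{endomorphisms}. An input of $\CSP(\A)$ is an instance with $D_x=A$, and it inherits the polymorphisms of $\A$.

An operation $w$ of arity at least $3$ is a \emph{WNU} if $w(x,\dots,x,y,x,\dots,x)$ does not depend on the position of $y$. It need not be idempotent. It is \emph{special} if it is idempotent and $w(x,\dots,x,w(x,\dots,x,y))=w(x,\dots,x,y)$. An operation $\mal$ is \emph{Maltsev} if $\mal(x,x,y)=\mal(y,x,x)=y$. In a \emph{minor identity}, each side is one operation symbol applied to variables. An instance \emph{avoids} a prime $q$ if it has a WNU polymorphism whose arity is divisible by $q$.

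For a finite set $T$, the instance $I^{(T)}$ has a variable $(x,\bar a)$ with domain $D_x$ for every $x$ and $\bar a\in D_x^T$. For every constraint $(X,R)$ and every $(s_i)_{i\in T}\in R^T$, it imposes $R$ on the variables $(x,(s_i(x))_{i\in T})$ with $x\in X$. Its solutions are the polymorphisms of $I$ with arguments indexed by $T$. We write $I^{(1)}$ if $|T|=1$. Idempotent polymorphisms of $I$ act on $I^{(T)}$, also after fixing the values of some variables by unary constraints.

\paragraph{Cores.}
An instance is a \emph{core} if all components of all its endomorphisms are bijective. Every instance has an endomorphism $e=e\circ e$ whose image, with domains $e(D_x)$ and relations $e(R)$, is a core. A polymorphism $f$ gives the polymorphism $e\circ f$ of the core. Composing it with the inverse of the automorphism $a\mapsto e(f(a,\dots,a))$ makes it idempotent. This preserves minor identities and the Maltsev identities. Likewise, the polymorphisms of a template and the idempotent polymorphisms of its core satisfy the same systems of minor identities.

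\begin{lemma}\label{lem:special}
If a $(d,r)$-instance has a WNU polymorphism and avoids the primes in a finite set $Q$, then its core has a special WNU polymorphism whose arity is divisible by every $q\in Q$.
\end{lemma}
\begin{proof}
For idempotent WNUs $w,w'$, the operation $w*w'=w(w'(\bar x_1),\dots,w'(\bar x_N))$ on disjoint blocks of variables is a WNU, and the arities multiply. Combine the given WNUs in this way and take the $d!$-th $*$-power. The result is special because the $d!$-th iterate of a map on at most $d$ points is a retraction.
\end{proof}

\paragraph{Pseudo-Solutions.}
A \emph{pseudo-solution of level $k$} over a ring assigns a weight $\mu(g)$ to every partial assignment $g$ of at most $k$ variables. We require $\mu(\emptyset)=1$, $\mu(g)=0$ if $g$ violates a constraint, and
\[\mu(g)=\sum_{a\in D_x}\mu(g\wedge x=a)\qquad\text{whenever }|g|<k.\]
Contradictory conjunctions have weight $0$. The \emph{support} consists of all $g$ with $\mu(g)\ne0$. A \emph{$k$-strategy} is a non-empty family of partial assignments of at most $k$ variables that violate no constraint. It must be closed under restriction, and every member with fewer than $k$ variables must extend within the family to any further variable. The $k$-consistency algorithm computes the largest $k$-strategy, which is closed under polymorphisms.

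We use three constructions on pseudo-solutions over a field. Each has an evident counterpart for strategies and preserves the containment of the support in a strategy.
\begin{description}[itemsep=2pt]
\item[Conditioning.] If $\mu(g)\neq0$, then $\mu(g\wedge\cdot)/\mu(g)$ has level $k-|g|$, and its support agrees with $g$.
\item[Products.] Multiplying the weights of $j$ pseudo-solutions of level $k$ gives one of level $k$ for the $j$-th power of $I$, which has domains $D_x^j$ and relations $R^j$.
\item[Mapping.] Suppose that every variable of an instance $J$ is given as a function of one variable of $I$, and that the images of the support, or of the strategy, violate no constraint of $J$. Summing over preimages gives a pseudo-solution of $J$ of the same level. For functions of $c$ variables, the level is divided by $c$.
\end{description}
In particular, we can apply a polymorphism to a product of pseudo-solutions, or pass to the core, without losing levels.

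\paragraph{The Algorithms.}
We follow the definitions in~\cite[Section~5]{LP}. Let $r$ bound the arity of $\A$ and let $k\ge r$. The width-$k$ affine relaxation accepts if there is an integral pseudo-solution $\Psi$ of level $k$. The $\Z$-affine $k$-consistency algorithm also requires the support of $\Psi$ to lie in a $k$-strategy. BA$^k$ requires it to lie in the support of a non-negative rational pseudo-solution $\Phi$ of level $k$. We call such a pair $(\Phi,\Psi)$ a \emph{$k$-certificate}. The support of $\Phi$ is a $k$-strategy, so an instance with a $k$-certificate is accepted by both hierarchies on all levels up to $k$.

\begin{lemma}\label{lem:clap}
If an unsatisfiable instance of $\CSP(\A)$ has a $2r$-certificate, then neither BLP+AIP nor CLAP solves $\CSP(\A)$.
\end{lemma}
\begin{proof}
The weights on single constraints make BLP+AIP accept. By~\cite[Section~5.3]{LP}, CLAP solves the same templates as its variant that runs BLP+AIP once after the pruning. Conditioning $\Phi$ on a constraint tuple of positive weight gives a solution of the linear program that uses only tuples of positive $\Phi$-weight. So none of these is ever pruned, and the variant accepts.
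\end{proof}

\section{Separating Primes}

Let $t(x,y)$ be a binary polymorphism of a template or an instance. A \emph{splitting} of its second argument is a polymorphism $f(x;\bar y)$ with $f(x;y,\dots,y)=t(x,y)$. The second argument \emph{carries} a system $\Sigma$ of minor identities if there are splittings that satisfy $\Sigma$ in $\bar y$ for every fixed $x$. It is \emph{$p$-blind} if it carries the WNU identities of arity $p^2$. The same terms apply to the first argument. Thus $\A$ separates $p$ and $q$ if and only if some binary polymorphism has a $p$-blind first and a $q$-blind second argument.

\begin{lemma}\label{lem:iterate}
Let all domains have size at most $d$, and let $t'(x,\cdot)$ be the $d!$-th iterate of $t(x,\cdot)$. Then $t'(x,t'(x,y))=t'(x,y)$, and each argument of $t'$ carries every system carried by the same argument of $t$. The symmetric statement holds for iteration in the first argument.
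\end{lemma}
\begin{proof}
The identity holds since $t'(x,\cdot)$ is a retraction. Replace a splitting $f$ of the second argument by $t(x,\dots t(x,f(x;\bar y))\dots)$, and a splitting $f$ of the first argument by $f(\bar x;\dots f(\bar x;y)\dots)$.
\end{proof}

\begin{lemma}\label{lem:combine}
If $\A$ separates $p$ from every prime in a finite set $Q$, then it has a binary polymorphism whose second argument is $p$-blind and whose first argument is $q$-blind for all $q\in Q$.
\end{lemma}
\begin{proof}
For $Q=\emptyset$, take the first projection. If $t$ works for $Q$ and $t'$ for $Q'$, then $t(t'(x,y),y)$ works for $Q\cup Q'$. Indeed, write $f$ and $f'$ for the relevant splittings of $t$ and $t'$. For $q\in Q$ use $f(t'(x_1,y),\dots,t'(x_{q^2},y);y)$, for $q\in Q'$ use $t(f'(\bar x;y),y)$, and for $p$ use $f(f'(x;\bar y);\bar y)$.
\end{proof}

A \emph{section} of an algebra is a quotient of a subalgebra that has at least two elements. It is \emph{$p$-affine} if it is a vector space over $\Z_p$ on which all operations are affine and $x-y+z$ is a term operation.

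\begin{theorem}[Zhuk {\cite[Section~4]{Z21}}]\label{thm:wnu}
Let $N\ge3$. A finite idempotent algebra has a WNU term operation of arity $N$ unless it has a section whose operations are projections, or a $p$-affine section for a prime $p$ dividing $N$.
\end{theorem}

\begin{corollary}\label{cor:small}
A template that separates some two primes is tractable. A tractable template $\A$ separates $p$ and $q$ whenever $q>|A|$. If also $|A|\le3$, then it separates every two distinct primes.
\end{corollary}
\begin{proof}
Consider the algebra of idempotent polymorphisms of the core. Projections satisfy neither the identities of Definition~\ref{def:sep} nor the WNU identities. So under either hypothesis there is no section of projections. The first claim follows by taking a large prime $N$.

If there is also no $q$-affine section, there is a WNU $g$ of arity $q^2$, and $t(x,y)=g(y,\dots,y)$ separates every prime from $q$. This applies if $q>|A|$. For $|A|\le3$ it applies to $q=2$ or $q=3$, because a $3$-affine section is then the whole algebra and has no other sections.
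\end{proof}

A linear system $L$ over $\Z_p$ defines a system $\Sigma_L$ of minor identities. Every variable $v$ has a symbol $f_v$ with arguments indexed by $\Z_p$. Every equation $e$ has a symbol $f_e$ with arguments indexed by the assignments $\tau$ that satisfy $e$. The identities are $f_e((z_{\tau(v)})_\tau)=f_v((z_i)_{i\in\Z_p})$ for all $v$ occurring in $e$.

\begin{lemma}\label{lem:carry}
Let $L_p$ and $L_q$ be unsatisfiable systems over $\Z_p$ and $\Z_q$. If $\A$ has a binary polymorphism $t$ whose first argument carries $\Sigma_{L_p}$ and whose second carries $\Sigma_{L_q}$, then $\A$ separates $p$ and $q$.
\end{lemma}
\begin{proof}
Work with the idempotent polymorphisms of the core, whose universe we call $C$. By Lemma~\ref{lem:iterate}, assume $t(x,t(x,y))=t(x,y)$. Make $U=\prod_{a\in C}t(a,C)$ an algebra by letting every splitting $f$ of the second argument act on the $a$-th factor as $t(a,f(a;\cdot))$. This algebra is idempotent and satisfies $\Sigma_{L_q}$. Its operations include the projections and are closed under composition.

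The sections of $U$ also satisfy $\Sigma_{L_q}$. In a section of projections, the coordinates selected by the $f_v$ would solve $L_q$. In a $q$-affine section, take a vector $u$ and a linear form $\ell$ with $\ell(u)=1$, and give $v$ the value
\[\ell\big(f_v((iu)_i)\big)=\ell\big(f_e((\tau(v)u)_\tau)\big).\]
Since $f_e$ is linear and idempotent, these values would satisfy every equation $e$. So neither kind of section exists. By Theorem~\ref{thm:wnu}, some splitting $f$ acts on $U$ as a WNU of arity $q^2$. Then $t(x,f(x;t(x,y_1),\dots,t(x,y_{q^2})))$ shows that the second argument of $t$ is $q$-blind.

Now iterate $t$ in the first argument and argue symmetrically. The second argument stays $q$-blind by Lemma~\ref{lem:iterate}.
\end{proof}

\section{Hard Instances for the Affine Algorithms}

Both lower bounds use the following known property of Tseitin systems over expanders; see~\cite{BG}.

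\begin{lemma}\label{lem:tseitin}
For every prime $p$ and every $m$, there is a connected unsatisfiable system of $O(m)$ equations $\pm y_1\pm y_2\pm y_3=c$ over $\Z_p$ that has a non-negative rational pseudo-solution of level $m$ whose denominators are powers of $p$.
\end{lemma}
\begin{proof}
Take an oriented $3$-regular graph $G$ with edge expansion at least a constant $\eta>0$ and with $N=O(m)$ vertices, where $\eta N/4>m$. The variables are the edges. The net outflow must be $1$ at one vertex and $0$ at all others, which is impossible.

Let $X$ be a set of at most $m$ edges. Then $G-X$ has a component with more than $N/2$ vertices. Otherwise some union of components would have between $N/4$ and $N/2$ vertices and more than $m$ boundary edges. Choose $v$ in this large component, take a uniform solution of all equations except the one at $v$, and restrict it to $X$. The resulting distribution does not depend on $v$, since flow can be moved along paths in $G-X$. For $X\subseteq X'$ the same $v$ can be used, so these distributions are consistent. If $X$ contains all edges at a vertex, then that vertex is not $v$, and its equation holds.
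\end{proof}

\subsection{The Linear Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Suppose that $\A$ does not separate the distinct primes $p$ and $q$. For $m\ge2r$, we construct an unsatisfiable instance of size $O(m)$ with an $m$-certificate. Together with Lemma~\ref{lem:clap}, this proves the claim.

Take $L_p$ and $L_q$ from Lemma~\ref{lem:tseitin} for level $3m$. We define \emph{nodes} $\nu$ with label sets $\Lambda_\nu$. The root has the labels $\alpha$ and $\beta$. Every variable and every equation of $L_p$ is a node, labeled by its values, respectively its satisfying assignments, and by the idle label $\beta$. The nodes of $L_q$ are defined in the same way with the idle label $\alpha$. Labels of an equation map to labels of its variables by restriction, and labels of a variable map to labels of the root. All these maps fix the idle labels. The other labels of $L_p$ go to $\alpha$ at the root, and those of $L_q$ go to $\beta$.

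Take the disjoint union of the powers $\A^{\Lambda_\nu}$. For each of the maps $\pi\colon\Lambda_\nu\to\Lambda_{\nu'}$ and each $u\in A^{\Lambda_{\nu'}}$, add an equality constraint between $u$ and $u\circ\pi$. Contracting the equalities gives an instance $\mathbf B$ of size $O(m)$. A homomorphism $\mathbf B\to\A$ is a binary polymorphism together with splittings as in Lemma~\ref{lem:carry}. Hence $\mathbf B$ is unsatisfiable.

Label the root and all nodes of $L_q$ by $\alpha$, label the nodes of $L_p$ according to the pseudo-solution of $L_p$, and evaluate each $u\in A^{\Lambda_\nu}$ at the label of $\nu$. Every element depends on at most three variables of $L_p$, so mapping gives a non-negative pseudo-solution of level $m$ before contraction. As $m\ge3$, elements joined by a chain of equalities agree with probability one. As $m\ge2r$, restricting to representatives therefore gives a pseudo-solution $\Phi_p$ of $\mathbf B$. Define $\Phi_q$ symmetrically. Choose $j$ such that $p^j\Phi_p$ and $q^j\Phi_q$ are integral, and integers $a,b$ with $ap^j+bq^j=1$. Then
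\[\Phi=\tfrac12(\Phi_p+\Phi_q),\qquad\Psi=ap^j\Phi_p+bq^j\Phi_q\]
is an $m$-certificate.
\end{proof}

\subsection{Four Elements}

In the following two templates, all elements other than $*$ are called \emph{active}.

\begin{proof}[Proof of Theorem~\ref{thm:small}(1)]
The second assertion is Corollary~\ref{cor:small}. For the first, take the universe $\Z_3\cup\{*\}$ and, for $c\in\{0,1\}$, the relations
\begin{align*}
E_c&=\{(x,y,z)\in\Z_3^3\mid x+y+z=c\}\cup\{(*,*,*)\},\\
P_c&=\{(x,y,z)\mid\text{the number of active entries is $c$ modulo $2$}\}.
\end{align*}
A Maltsev polymorphism returns $x-y+z$ on three active arguments, the active argument if there is exactly one, and $*$ otherwise.

Two elements have the same activity if and only if they begin a tuple of $E_0$. So every polymorphism induces an operation on the activities in $\Z_2$. By $P_0$ and $P_1$, this operation is linear with coefficient sum $1$. Suppose that $t$ has a $2$-blind first and a $3$-blind second argument. The four coefficients in the splitting of the first argument are equal and sum to $0$, so $t$ induces the second projection. For the splitting $g$ of the second argument, $g(*;\cdot)$ is therefore a $9$-ary WNU on $\Z_3$. By $E_0$ and $E_1$, it is affine with coefficient sum $1$. But its nine coefficients are equal and sum to $0$. Hence the template does not separate $2$ and $3$.
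\end{proof}

\subsection{Three Elements}

\begin{proof}[Proof of Theorem~\ref{thm:small}(2)]
Take the universe $\Z_2\cup\{*\}$, the unary relation $\{0\}$, and the relations
\begin{align*}
E_c&=\{(x,y,z)\in\Z_2^3\mid x+y+z=c\}\cup\{(*,*,*)\}\qquad(c\in\Z_2),\\
H&=\{(x,y,z)\mid\text{if $x$ is active, then $y$ or $z$ is active}\}.
\end{align*}
They are preserved by the ternary WNU that adds three active arguments, returns $*$ on $(*,*,*)$, and otherwise returns the first active argument. This operation appears in~\cite[Section~1.2]{Z24} as an example with few symmetric term operations. Level $O(\sqrt n)$ suffices by Corollary~\ref{cor:small} and Theorem~\ref{thm:main}(1), which is proved in Section~\ref{sec:several}. By Lemma~\ref{lem:clap}, it remains to construct unsatisfiable instances of size $O(m^2)$ with a $k$-certificate for $k=m-1$.

The \emph{pyramid} has nodes $(i,j)$ for $1\le j\le i\le m$. Its root is $(1,1)$, its leaves have $i=m$, and the children of any other node $(i,j)$ are $(i+1,j)$ and $(i+1,j+1)$. Require the root to be $0$ and impose $H$ on every inner node and its children. For every leaf $\ell$, add a separate copy of the system of Lemma~\ref{lem:tseitin} for $p=2$, written with $E_0$ and $E_1$, and impose $H(\ell,y,y)$ for one variable $y$ of this copy. In a solution, some leaf would be active, and so would its whole copy. Hence there is no solution.

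Let $P$ be a non-empty union of downward paths to leaves that contains the root. Give the nodes in $P$ the value $0$, use the product of the pseudo-solutions from Lemma~\ref{lem:tseitin} on the copies at the leaves in $P$, and give everything else the value $*$. Let $\Phi$ be the average over all such $P$.

A set $U$ of nodes \emph{blocks} a node $v$ if it meets every downward path from $v$ to a leaf. Consider sets of at most $k$ nodes. A \emph{move} adds to $U$, or removes from it, a node $v$ that is a leaf or is blocked by $U\setminus\{v\}$. Let $\mathcal R$ be the family of sets reachable from $\emptyset$.

No set in $\mathcal R$ blocks the root, by an argument of Cook~\cite{Cook}. In a sequence of moves, the first set $U$ that does so arises by adding a leaf. Some path from the root then meets $U$ only in that leaf. At each of the $m-1$ inner nodes of this path, branch off to the other child and continue in the same direction down to a leaf. These branches are disjoint from each other and from the path, and each must meet $U$. Thus $|U|\ge m$, a contradiction.

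Consider a partial assignment of at most $k$ variables that maps a set $U$ of nodes to $*$, a set $W$ of nodes to $0$, and possibly some variables of the copies to $*$. Let $\Psi$ give it the weight
\[\sum_{W'\subseteq W}(-1)^{|W'|}\,[\,U\cup W'\in\mathcal R\,],\]
and give all other partial assignments weight $0$. These weights satisfy the summation equations, and $\Psi(\emptyset)=1$. Suppose that the displayed weight is non-zero. Then $W$ contains no leaf, since otherwise the terms cancel in pairs. Add to $U$ the leaves whose copies the assignment touches. This keeps $|U\cup W|\le k$ and does not change the sum. Now $U$ blocks no node of $W$, again because of cancellation. It does not block the root either, because some superset of $U$ lies in $\mathcal R$. Choose downward paths avoiding $U$ from the root and from all nodes of $W$. Their union $P$ shows that the assignment lies in the support of $\Phi$. So $(\Phi,\Psi)$ is a $k$-certificate.
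\end{proof}

\section{Instances with a Single Prime}

We prove both upper bounds in Theorem~\ref{thm:main}(1) together. In the \emph{general setting}, a \emph{$p$-witness of level $k$} is a pseudo-solution of level $k$ over $\Z_p$ together with a $k$-strategy containing its support, and we put $\lambda(n)=\sqrt n$. In the \emph{Maltsev setting}, all instances have a Maltsev polymorphism, a $p$-witness is just a pseudo-solution over $\Z_p$, and $\lambda(n)=1$.

\begin{theorem}\label{thm:single}
In both settings, for all $d,r$ there is a $C$ such that the following holds for every prime $p$. Let $I$ be a $(d,r)$-instance with $n$ variables that has a WNU polymorphism and avoids all primes $q\le d$ other than $p$. If $I$ has a $p$-witness of level at least $C\lambda(n)$, then $I$ is satisfiable.
\end{theorem}

Call $I$ \emph{prepared} if it is a core with a special WNU polymorphism $w$ such that
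\begin{enumerate}
\item the arity $N$ of $w$ is divisible by all primes $q\le d$ other than $p$, and
\item every algebra $(D_x;w)$ of size $d$ has a congruence $\theta_x$ whose quotient is a non-trivial power of $\Zp=(\Z_p;\,x_1+\dots+x_N)$. In the Maltsev setting, the Maltsev polymorphism also preserves $\theta_x$.
\end{enumerate}
We first treat the algebras on which the proof will end. Then we show, separately in the two settings, that instances can be prepared.

\subsection{Rounding over $p$-Minimal Algebras}

Let $N\equiv1\pmod p$. We call a finite algebra $(B;w)$ with a special WNU of arity $N$ \emph{$p$-minimal} if the following holds: whenever $z$ has a non-zero coefficient in the operation that a term $f(z,\bar y)$ defines on $\Zp$, all maps $f(\cdot,\bar b)$ with $\bar b$ from $B$ are permutations of $B$. This is a variant of E-minimality~\cite{HM}. The next lemma corresponds to the supernilpotent case in~\cite[Sections~2.3 and~2.4]{Z26}, obtained there with Barto and Kompatscher by counting subwords. We give a direct proof.

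\begin{lemma}\label{lem:minimal}
There is a $k_0=k_0(d,r)\geq r$ such that the following holds. If the domains $B_x$ of a $(d,r)$-instance are $p$-minimal algebras under a polymorphism $w$, and it has a pseudo-solution of level $k_0$ over $\Z_p$, then it is satisfiable.
\end{lemma}
\begin{proof}
Assume $d\ge2$. Subalgebras and finite products of $p$-minimal algebras are $p$-minimal. On such an algebra $P$, the map $w(\cdot,y,\dots,y)$ is both a permutation and a retraction, so it is the identity. Hence $\mal(x,y,z)=w(x,y,\dots,y,z)$ is Maltsev on $P$. On $\Zp$ it equals $x-y+z$. We need two facts.

\emph{(a) For every non-empty maximal subalgebra $P'$ of $P$, there is a homomorphism $h$ of $P$ onto $\Zp$ with $h^{-1}(0)=P'$.} Take $o\in P'$ and $b\notin P'$. Let $Q\le P\times\Zp$ be generated by $P'\times\{0\}$ and $(b,1)$. It projects onto both factors. Its elements have the form $(f(b,\bar a),c)$, where $\bar a$ is from $P'$ and $c$ is the first coefficient of $f$. If $c\ne0$, then $f(\cdot,\bar a)$ permutes both $P$ and $P'$, so $f(b,\bar a)\notin P'$. If $(u,c),(u,c')\in Q$, then $\mal$ applied to $(o,0)$ and these two pairs gives $(o,c'-c)\in Q$, so $c=c'$. Thus $Q$ is the graph of a homomorphism $h$, and $h^{-1}(0)=P'$ by maximality.

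\emph{(b) The maps $f(\cdot,\bar b)$ on $P$ for which $f$ has first coefficient $1$ form a $p$-group.} In~(a), the permutations $\mal(\cdot,u,v)$ show that all fibers of $h$ have the same size. By induction, the size of every $p$-minimal algebra is a power of $p$. The maps in question form a permutation group and also a subalgebra of $P^P$, which proves~(b).

Say that a function $\prod_xB_x\to\Z_p$ has \emph{degree} at most $k$ if it is a sum of functions of at most $k$ variables each. Such functions have a basis consisting of the indicators of partial assignments that avoid one fixed value in each domain. A pseudo-solution of level $k$ defines a linear functional on them, which we extend to all functions. It is therefore the system of marginals of a weight function $\nu\colon\prod_xB_x\to\Z_p$.

Suppose that $\nu$ vanishes outside a subalgebra $T\le\prod_xB_x$ and that its marginals form a pseudo-solution of level $k\ge r$. For every constraint $(X,R)$, the projection $T_X$ meets $R$, since the total weight is $1$. If $T_X\not\subseteq R$, use~(a) to choose a homomorphism $h_R$ of $T_X$ onto $\Zp$ that vanishes on $T_X\cap R$. Then
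\begin{equation}\label{eq:ideal}
\sum_{s\in T}\nu(s)\,h_R(s)F(s)=0\qquad\text{for all $F$ of degree at most $k-r$.}
\end{equation}
Let $h=(h_R)_R$. The image $h(T)$ is an affine subspace, and it contains $\sum_s\nu(s)h(s)=0$. So $T'=h^{-1}(0)$ contains an element $o$. Choose $s_1,\dots,s_t\in T$ whose images form a basis of $h(T)$. Write $h(s)=\sum_iu_i(s)h(s_i)$, where the $u_i$ are linear combinations of the $h_R$. With $\gamma_i=\mal(\cdot,s_i,o)$ and exponents in $\{0,\dots,p-1\}$, the formula
\[\rho(s)=\gamma_1^{u_1(s)}\cdots\gamma_t^{u_t(s)}(s)\]
defines a map $\rho\colon T\to T'$.

By~(b), the $\gamma_i$ act on each $B_x$ as elements of a $p$-group. Their permutation matrices $1+M_i$ over $\Z_p$ are thus simultaneously unitriangular in some basis, and every product of $d$ of the $M_i$ is zero. Therefore
\[\prod_i(1+M_i)^{u_i}=\prod_i\sum_{j<p}\binom{u_i}{j}M_i^j\]
is a polynomial of degree less than $d$ in the $u_i$, whose constant term is the identity. It follows that, on $T$, the difference $[\rho(s)_x=b]-[s_x=b]$ is a sum of terms $h_RF$ with $F$ of degree at most $dr-r$. For a product of at most $k'=\lfloor k/(dr)\rfloor$ indicators, the corresponding difference is a sum of terms $h_RF$ with $F$ of degree at most $k-r$. By~\eqref{eq:ideal}, the image of $\nu$ under $\rho$ has the same marginals as $\nu$ up to level $k'$.

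So we may replace $(T,k)$ by $(T',k')$. Every projection $T_X$ not contained in its relation $R$ becomes strictly smaller. Starting with the full product and $k_0=r(dr)^{d^r}$, we reach a non-empty set of solutions after at most $d^r$ rounds.
\end{proof}

\subsection{Preparation in the General Setting}

We recall some notions from~\cite{Z20}. An instance is \emph{$1$-consistent} if every relation projects onto the domains of its variables. A \emph{path} is a sequence of variables in which consecutive ones lie in the scope of a specified constraint. It \emph{connects} $a$ to $b$ if its positions can be given values, from $a$ to $b$, such that consecutive pairs lie in the projections of these constraints. A $1$-consistent instance is \emph{cycle-consistent} if every closed path at a variable connects each of its values to itself.

A \emph{piece} is a set of projections of constraints whose scopes form a connected hypergraph. Its paths divide the pairs $(x,a)$ into connected classes. In a $1$-consistent instance, each class contains a value of every variable of the piece. The piece is \emph{linked} if there is only one class. The instance is \emph{irreducible} if, in every piece that is not linked, every value of every variable extends to a solution of the piece.

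A \emph{reduction} is a family of subalgebras $D'_x\le D_x$. It is \emph{proper} if some $D'_x\neq D_x$, and \emph{$1$-consistent} if the restricted instance is. Absorbing, central, and PC reductions are called \emph{nonlinear}. We only need that this property depends on nothing but the set of pairs $(D_x,D'_x)$.

\begin{theorem}[Zhuk {\cite[Theorem~5.1 and Section~9]{Z20}}]\label{thm:zhuk}
Let $I$ be a cycle-consistent irreducible instance with a special WNU polymorphism $w$ of arity $N$.
\begin{enumerate}
\item If some $(D_x;w)$ with at least two elements has no quotient $(\Z_q;\,x_1+\dots+x_N)$ with $q$ prime, then $I$ has a proper $1$-consistent nonlinear reduction.
\item If $I$ has a solution, then it has a solution inside every $1$-consistent nonlinear reduction.
\end{enumerate}
\end{theorem}

\noindent In~\cite{Z20}, all domains are subalgebras of one finite algebra. This is no restriction, since finitely many idempotent algebras embed into their product.

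\begin{lemma}\label{lem:quotients}
If the instance in Theorem~\ref{thm:zhuk} is a core, then every domain with at least two elements has a quotient $(\Z_q;\,x_1+\dots+x_N)$ with $q$ prime.
\end{lemma}
\begin{proof}
Closed paths in $I^{(1)}$ project to closed paths in $I$, so $I^{(1)}$ is cycle-consistent. It is also irreducible. To see this, take a piece of $I^{(1)}$ and its image in $I$. A path between two copies of the same variable projects to a closed path, so it connects every value to itself. Hence the piece is linked if its image is. If the image is not linked, its solutions pull back to the piece and cover all values.

If the lemma fails, $I$ has a proper $1$-consistent nonlinear reduction $(D'_x)$. Restricting each $(x,a)$ to $D'_x$ is such a reduction of $I^{(1)}$. The identity is a solution of $I^{(1)}$, so there is a solution inside the reduction. This is an endomorphism of $I$ that is not bijective.
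\end{proof}

\begin{lemma}\label{lem:prepgen}
In the general setting, let $I$ be as in Theorem~\ref{thm:single}, with a witness of level $k\ge(d+1)m+r+3$, where $m=\lceil\sqrt n\,\rceil$. By shrinking domains and relations, we obtain a prepared instance with a witness of level $k-dm$.
\end{lemma}
\begin{proof}
Pass to the core and take $w$ from Lemma~\ref{lem:special}. Let $\mu$ be the pseudo-solution and $\kappa$ the largest $k$-strategy. For $g$ with $\mu(g)\neq0$ and $|g|\le dm$, let $\kappa^g$ be the strategy conditioned on $g$. Let $I^g$ be the instance whose domains and relations are the assignments in $\kappa^g$ on the respective variables and scopes. They are invariant under $w$, because $w$ is idempotent. The instance $I^g$ is $1$-consistent. It is also cycle-consistent: we can walk along a closed path within $\kappa^g$ while keeping the value of its first variable.

Start with $g=\emptyset$. Suppose that $I^g$ has a piece with more than $m$ variables that is not linked. Choose a variable $x$ in it and a value $a$ such that $g'=(g\wedge x=a)$ has non-zero weight. Walking to $x$ within $\kappa^{g'}$ shows that every remaining value of a variable of the piece lies in the class of $(x,a)$. So more than $m$ domains shrink when we replace $g$ by $g'$. The domain sizes sum to at most $dn\le dm^2$, so the process stops with $|g|\le dm$. Now every piece that is not linked has at most $m$ variables, and $\kappa^g$ extends each of its values to a solution of the piece. Thus $I^g$ is irreducible. Conditioning gives it a witness of level $k-dm$.

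Finally, pass to the core of $I^g$. The retraction maps connecting paths to connecting paths and solutions of pieces to solutions of pieces. So cycle-consistency and irreducibility persist. Apply Lemmas~\ref{lem:special} and~\ref{lem:quotients}. A quotient $\Z_q$ has $q\le d$ and, by idempotency, $q\nmid N$. Hence $q=p$.
\end{proof}

\subsection{Preparation in the Maltsev Setting}

Here we regard the domains as idempotent algebras $(D_x;w,\mal)$. We use two standard facts; see~\cite{FM}. A subdirect product of two simple Maltsev algebras is the full product or the graph of an isomorphism. An abelian Maltsev algebra is affine over a module.

\begin{lemma}\label{lem:interpolate}
Let $E_1,\dots,E_l$ be finite simple non-abelian algebras of the same size with a common Maltsev term. Let $F_i\colon E_i^j\to E_i$ be operations that commute with all isomorphisms between the $E_i$ and return their first argument on all tuples that do not generate $E_i$. Then one term defines all $F_i$.
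\end{lemma}
\begin{proof}
Consider the algebra of $j$-ary term operations on this family, and the kernels of its evaluations at the tuples $z\in E_i^j$. If $z$ generates $E_i$, its kernel $\theta$ is maximal with a non-abelian quotient. Such a $\theta$ is meet-prime: if $\alpha,\beta\not\le\theta$ and $\alpha\wedge\beta\le\theta$, then $[1,1]\le[\alpha,\beta]\vee\theta=\theta$, which is false. By comparing sizes, any kernel below $\theta$ equals $\theta$ and belongs to an image of $z$ under an isomorphism. So $\theta$ does not contain the meet of the remaining kernels. By permutability, we can change the value of a term at $z$ arbitrarily while affecting only these images. Start with the first projection and correct one isomorphism class of generating tuples at a time.
\end{proof}

A pseudo-solution \emph{confines} $y$ to a set if every member of its support that is defined on $y$ takes a value in this set. The next proof adapts the induction of Baker and Pixley~\cite{BP} to pseudo-solutions.

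\begin{lemma}\label{lem:confine}
Let $Y$ be a set of variables whose domains have simple non-abelian quotients $E_y$, all of size $s$. If there is a pseudo-solution $\mu$ of level $2k+3$ over $\Z_p$, then there is one of level $k$ that confines every $y\in Y$ to a proper subalgebra of $D_y$.
\end{lemma}
\begin{proof}
We read all values of $y\in Y$ in $E_y$. An \emph{event} $\mathcal E$ on a set of variables is a set of assignments to them, and its weight is the sum of their weights. Let $S(y)$ consist of all $a\in E_y$ with $\mu(\mathcal E\wedge y=a)\ne0$ for some event on at most $k$ variables. Call $y$ \emph{full} if $S(y)$ generates $E_y$. The restriction $\mu_0$ of $\mu$ to level $k$ confines every other $y$ to a proper subalgebra of $E_y$.

A \emph{link} from $x$ to $y$ is an isomorphism $\sigma\colon E_x\to E_y$ such that
\[\mu(\mathcal E\wedge x=a)=\mu(\mathcal E\wedge y=\sigma a)\]
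for all $a$ and all events on at most $k+1$ variables. Links are closed under composition and inversion, and they preserve fullness. If $\mathcal E$ shows that $a\in S(x)$, then applying the definition to $\mathcal E\wedge x=a$ gives
\begin{equation}\label{eq:link}
\mu(\mathcal E\wedge x=a\wedge y=\sigma a)\ne0.
\end{equation}
In particular, the only link from a full variable to itself is the identity. So we can choose, for the full variables, enumerations $u_y\in E_y^s$ of $E_y$ that are matched by all links.

Let $Q_{xy}$ be the set of pairs $(a,b)$ such that some pseudo-solution of level $k$ confines $x$ to $\{a\}$ and $y$ to $\{b\}$. By taking products, $Q_{xy}$ is a subalgebra of $E_x\times E_y$. By conditioning, it contains $(a,b)$ whenever $\mu(\mathcal E\wedge x=a\wedge y=b)\ne0$ for an event on at most $k+1$ variables. Hence it projects onto the factor of each full variable. Let $x$ be full. If $\sigma$ is a link from $x$ to $y$, then $Q_{xy}$ contains its graph by~\eqref{eq:link}. If there is no link, then $Q_{xy}$ is not the graph of an isomorphism, since that isomorphism would be a link. In this case, $Q_{xy}$ is the full product or projects into a proper subalgebra of $E_y$.

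Consider pseudo-solutions of level $k$ for the $s$-th power of the instance. Say that one \emph{serves} a full variable $y$ if it confines $y$ to $\{u_y\}$. It serves a variable $y$ that is not full if it confines $y$ to $B^s$ for some proper subalgebra $B$ of $E_y$. Any two variables can be served together. If one of them is full, take a product of $s$ pseudo-solutions provided by $Q_{xy}$. Otherwise take the power $\mu_0^s$.

For $v_0,\dots,v_3\in E_y^s$, put $F(v_0;v_1,v_2,v_3)=v$ if two of $v_1,v_2,v_3$ equal a tuple $v$ that generates $E_y$, and $F(v_0;v_1,v_2,v_3)=v_0$ otherwise. By Lemma~\ref{lem:interpolate}, every coordinate of $F$ is defined by a term that is independent of $y$. Let $Z\subseteq Y$ contain distinct $z_1,z_2,z_3$, and let $\eta_i$ serve $Z\setminus\{z_i\}$. Apply $F$ to the product of $\mu_0^s,\eta_1,\eta_2,\eta_3$. At a full $y\in Z$, two of the last three inputs are $u_y$, and the output is $u_y$. At any other $y\in Z$, two of them are not generating, and the output is the value from $\mu_0^s$. So the result serves $Z$ and still has level $k$. By induction we can serve all of $Y$, and the first coordinate is the required pseudo-solution.
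\end{proof}

\begin{lemma}\label{lem:prepmal}
For all $d,k$ there is a $K$ such that, in the Maltsev setting, an instance as in Theorem~\ref{thm:single} with a witness of level $K$ can be shrunk to a prepared instance with a witness of level $k$.
\end{lemma}
\begin{proof}
Pass to the core, take $w$ from Lemma~\ref{lem:special}, and choose a simple quotient of every $(D_x;w,\mal)$ of size $d\geq2$. For each $s\le d$, apply Lemma~\ref{lem:confine} to the variables whose chosen quotient is non-abelian of size $s$, and restrict their domains accordingly.

Every domain that still has size $d$ has a simple abelian quotient. This is affine over a vector space of some characteristic $q\le d$. The WNU identities force all coefficients of $w$ to be the same endomorphism $\alpha$. Idempotency gives $N\alpha=1$, so $q=p$. Since $w$ is special, $\alpha=1$. Thus the quotient is a power of $\Zp$.

Pass to the core once more. This leaves the operations unchanged on the domains that keep size $d$. Make the WNU special again by taking a $*$-power, which still acts as the sum on the quotients.
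\end{proof}

\subsection{Proof of Theorem~\ref{thm:single}}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. By Lemma~\ref{lem:prepgen} or~\ref{lem:prepmal}, we may assume that $I$ is prepared and has a witness $\mu$ of level $C'\lambda(n)$, with $C'$ as large as we wish. If no domain has size $d$, the induction hypothesis applies. Otherwise $N\equiv1\pmod p$. On domains with fewer than $d$ elements, let $\theta_y$ be the full relation. Then all classes of all $\theta_y$ have fewer than $d$ elements.

Let $k_0$ be as in Lemma~\ref{lem:minimal}. Let $S_x$ be the set of values that $x$ takes in members of the support of $\mu$ with at most $k_0$ variables. We claim that if a $w$-term $f(z,y_1,\dots,y_j)$ is the first projection on $\Zp$, and $\bar b\in S_x^j$, then $f(\cdot,\bar b)$ is injective on $D_x$.

Obtain $J$ from $I^{(1)}$ by restricting every variable $(y,a)$ to the $\theta_y$-class of $a$, and by fixing $(x,a)$ to $f(a,\bar b)$ for all $a\in D_x$. This is a $(d-1,r)$-instance with at most $dn$ variables. It has the polymorphism $w$, and $\mal$ in the Maltsev setting. For each $i\le j$, condition $\mu$ on an assignment of at most $k_0$ variables that gives $x$ the value $b_i$. Take the product of these witnesses, and assign $f(a,\bar c)$ to $(y,a)$, where $\bar c\in D_y^j$ is the value of $y$. This element lies in the $\theta_y$-class of $a$. So we get a witness for $J$ of level $C'\lambda(n)-k_0$. By induction, $J$ has a solution. This is an endomorphism of the core $I$ whose $x$-component is $f(\cdot,\bar b)$, which proves the claim.

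Let $B_x$ be the subalgebra of $(D_x;w)$ generated by $S_x$. It is $p$-minimal. Indeed, let $f(z,\bar y)$ have first coefficient $c\ne0$, and let $\bar b$ be from $B_x$. By substituting terms, we may assume that $\bar b$ is from $S_x$. Iterate $f$ in its first argument $M=p(p-1)$ times. The result is the first projection on $\Zp$, because $c^M=1$ and $1+c+\dots+c^{M-1}=0$. By the claim, this iterate is injective at $\bar b$, and hence so is $f(\cdot,\bar b)$.

Up to level $k_0$, $\mu$ is a pseudo-solution of $I$ restricted to the $B_x$. Lemma~\ref{lem:minimal} yields a solution.
\end{proof}

\section{Instances with Several Primes}\label{sec:several}

Fix $d$ and a non-empty set $\Pi$ of primes up to $d$. An instance is \emph{$\Pi$-separated} if it has a WNU polymorphism, avoids all primes $q\le d$ outside $\Pi$, and has for every $p\in\Pi$ a binary polymorphism $t_p$ whose second argument is $p$-blind and whose first argument is $q$-blind for all $q\in\Pi\setminus\{p\}$.

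\begin{theorem}\label{thm:several}
In both settings, for all $d,r,\Pi$ there is a $C$ such that a $\Pi$-separated $(d,r)$-instance $I$ with $n$ variables is satisfiable whenever it has, for every $p\in\Pi$, a $p$-witness $\mu_p$ of level at least $C\lambda(n)$.
\end{theorem}
\begin{proof}
We use induction on $|\Pi|$. The case $|\Pi|=1$ is Theorem~\ref{thm:single}, so let $|\Pi|\ge2$. We may assume that $I$ is a core and that all polymorphisms in the hypothesis are idempotent. Let $S_x^p$ be the non-empty set of values that $x$ takes in members of the support of $\mu_p$ with at most $r$ variables. We can condition $\mu_p$ on any of these values at a cost of $r$ levels. All auxiliary instances below have at most $d^{|\Pi|}n$ variables, so their witnesses have sufficient level if $C$ is large. They inherit the idempotent polymorphisms of $I$.

\medskip\noindent\emph{Claim 1. We can choose $t_p$ such that $t_p(b,a)=a$ for all $x$, $b\in S_x^p$, and $a\in D_x$.}

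By Lemma~\ref{lem:iterate}, we may assume that $t=t_p$ satisfies $t(t(z,a),a)=t(z,a)$. Fix $x$ and $b\in S_x^p$. Obtain $J$ from $I^{(1)}$ by fixing $(x,a)$ to $t(b,a)$ for all $a\in D_x$. For $q\in\Pi\setminus\{p\}$, let $f$ be the WNU splitting of arity $q^2$ of the first argument of $t$. Using the operation $f(\cdot\,;a)$ at each variable $(y,a)$ gives a WNU polymorphism of $J$. It preserves the fixed values by the identity above. Hence $J$ avoids all primes $q\le d$ other than $p$.

Condition $\mu_p$ on $x=b$ and map each value $z$ of $y$ to the value $t(z,a)$ of $(y,a)$. This gives a $p$-witness for $J$. By Theorem~\ref{thm:single}, $t(b,\cdot)$ is a component of an endomorphism of $I$, and thus a permutation. Its $d!$-th iterate is the identity. So iterating $t$ in the second argument, as in Lemma~\ref{lem:iterate}, proves the claim.

\medskip
Now fix $p_0\in\Pi$, a variable $x$, and $c\in S_x^{p_0}$.

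\medskip\noindent\emph{Claim 2. For every non-empty $T\subseteq\Pi\setminus\{p_0\}$, $I$ has a polymorphism $\varphi^T$ with arguments indexed by $T$ whose $x$-component is constantly $c$ on $\prod_{p\in T}S_x^p$.}

We use downward induction on $T$. Obtain $J_T$ from $I^{(T)}$ by fixing $(x,\bar a)$ to $c$ for all $\bar a\in\prod_{p\in T}S_x^p$. For $p\in T$, let $g$ be the WNU splitting of arity $p^2$ of the second argument of $t_p$. Using $g(a_p;\cdot)$ at each variable $(y,\bar a)$ gives a WNU polymorphism of $J_T$. It preserves the fixed values, because $g(a_p;c,\dots,c)=t_p(a_p,c)=c$ by Claim~1. So $J_T$ avoids the primes in $T$ and is $(\Pi\setminus T)$-separated.

It remains to find witnesses for the primes in $\Pi\setminus T$. For $p_0$, condition $\mu_{p_0}$ on $x=c$ and give every $(y,\bar a)$ the value of $y$. For any other $q\in\Pi\setminus T$, condition $\mu_q$ on a value of $x$ in $S_x^q$, and map each value $z$ of $y$ to the value $\varphi^{T\cup\{q\}}_y(\bar a,z)$ of $(y,\bar a)$. By the induction on $|\Pi|$, $J_T$ has a solution $\varphi^T$. This proves the claim.

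\medskip
Take $T=\{p\}$ for some $p\ne p_0$. Then $\varphi^T$ is an endomorphism of a core that is constant on $S_x^p$, so $|S_x^p|=1$. This holds for every $x$. The resulting assignment is a solution, since on every scope some assignment has non-zero weight under $\mu_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $d=\max(|A|,2)$, let $r\geq2$ bound the arity of $\A$, and let $\Pi$ consist of all primes up to $d$. By Corollary~\ref{cor:small} and Lemma~\ref{lem:combine}, every instance of $\CSP(\A)$ is $\Pi$-separated. The algorithms accept all satisfiable instances. Conversely, if one of the two hierarchies accepts on level $k\ge r$, there is an integral pseudo-solution whose support lies in a $k$-strategy. Reducing it modulo $p$ gives a $p$-witness for every $p\in\Pi$. In the Maltsev setting no strategy is needed. Theorem~\ref{thm:several} now gives a solution if $k\ge C\lambda(n)$.
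\end{proof}

\section{Conclusion}

The failure discovered by Lichter and Pago occurs exactly when a template does not separate two primes. For Maltsev templates, this is the only obstacle to a constant level. For general templates it is not: the three-element example separates all primes and still needs level $\Theta(\sqrt n)$. A full description of the templates solved by a constant level must therefore also account for Horn clauses that depend on the outcome of linear systems. In our proof, the only step that costs more than a constant number of levels is Lemma~\ref{lem:prepgen}, so the remaining question concerns a single prime. It would also be interesting to know which growth rates between $1$ and $\sqrt n$ occur.

\end{document}
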